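\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\AG}{A_\Gamma}
\newcommand{\UG}{U(A_\Gamma)}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\Tw}{Tw}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\title{Cube complexes and virtual duality for automorphism groups of RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
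We determine the graphs $\Gamma$ for which the outer automorphism group of the right-angled Artin group $\AG$ is a virtual duality group, completing the answer to a question of Vogtmann. The criterion is a Cohen--Macaulay condition on the common neighbors of each minimal separator of $\Gamma$. It follows that $Aut(\AG)$ is a virtual duality group if and only if $\AG$ is a duality group. For every $\Gamma$ we give a formula for the gap between the lowest and highest degrees in which $Out(\AG)$ has cohomology with group ring coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Right-angled Artin groups (RAAGs) interpolate between free groups and free abelian groups, so it is natural to ask which common properties of $Out(F_n)$ and $GL(n,\Z)$ survive in the intermediate cases. This paper is about duality. A group $G$ with a finite classifying space is a {\em duality group} \cite{BE} if $H^*(G;\Z G)$ is torsion-free and concentrated in one degree $d$. Writing $D=H^d(G;\Z G)$, one then has $H^j(G;M)\cong H_{d-j}(G;D\otimes M)$ for every $G$-module $M$. A {\em virtual duality group} is one with a duality group of finite index. Borel and Serre proved that $GL(n,\Z)$ is a virtual duality group \cite{BS}, and Bestvina and Feighn proved the same for $Out(F_n)$ \cite{BF}.

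For the RAAG $\AG$ defined by a graph $\Gamma$, Brady and Meier showed that $\AG$ itself is a duality group exactly when the flag complex of $\Gamma$ is Cohen--Macaulay \cite{BM}. We then call $\Gamma$ Cohen--Macaulay. Vogtmann asked in \cite{Vog} whether virtual duality extends to $Out(\AG)$. Wade and Br\"uck found graphs for which it fails \cite{WB}, and Wiedmer showed that every RAAG has finite index in some $Out(\AG)$ \cite{Wie}. This left the problem of deciding for which graphs it holds. By work of Day and Wade \cite{DW}, $Out(\AG)$ is built from abelian groups, general linear groups and the {\em Fouxe-Rabinovitch groups} of free products. Apart from small cases, the only Fouxe-Rabinovitch groups for which we know of an earlier answer are $Out(F_n)$ and the pure symmetric automorphism groups treated in \cite{BMMM}.

We solve the problem for all graphs. For a set $S$ of vertices, let $S^\perp$ be the set of vertices adjacent to every vertex of $S$. A component $C$ of $\Gamma-S$ is {\em full} if each vertex of $S$ has a neighbor in $C$, and $S$ is a {\em minimal separator} if it has at least two full components. Theorem~\ref{main} says that $Out(\AG)$ is a virtual duality group if and only if, for every minimal separator $S$,
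\begin{enumerate}
\item $C\cap S^\perp$ is Cohen--Macaulay for each full component $C$, and
\item if there are three or more full components, then $S^\perp$ is Cohen--Macaulay.
\end{enumerate}
The same criterion applies to the untwisted subgroup $\UG$. It always holds when $\Gamma$ is Cohen--Macaulay, and we deduce that $Aut(\AG)$ is a virtual duality group if and only if $\AG$ is a duality group. When duality fails, Theorem~\ref{formula} measures by how much.

Our treatment of the top degree follows the work of Millard and Vogtmann on the virtual cohomological dimension of $\UG$ \cite{MV}. They use the fact that a compatible collection of partitions has two roles. It is a cube in a contractible complex, and when the partitions are nested it is also a family of commuting Whitehead automorphisms. Comparing the two roles gives the top degree of cohomology. We also need to find the bottom degree. In the cube complex of a Fouxe-Rabinovitch group, a direction in a cube can be traded for a copy of a free factor in the stabilizer. We show that, for a given stabilizer, cohomology with compact supports comes only from cubes of the largest possible dimension. So a direction in a cube counts for exactly one degree, and duality requires the free factor that replaces it to do the same. The proof reduces to nests of partitions, where it follows from convexity.

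Several ingredients are adapted from earlier work. We order trees by a norm as in \cite{CV}, and we study ascending partitions following the proof of the Bestvina--Feighn theorem by Bux, Smillie and Vogtmann \cite{BSV}. Proposition~\ref{ascending} is a homological variant of their connectivity theorem. The use of an equivariant spectral sequence follows \cite{BMMM}. The dimension of a Fouxe-Rabinovitch group was found in \cite{DSW}, and our normal series is an explicit version of the one in \cite{DW}.

Sections~\ref{basics} and~\ref{review} collect background on RAAGs, duality and outer space for a free product. Section~\ref{partitions} finds the lowest and highest degrees of cohomology for Fouxe-Rabinovitch groups. Section~\ref{separators} builds a normal series for $Out(\AG)$ with one step for each minimal separator. The main theorems are proved in Section~\ref{duality}, and Section~\ref{examples} gives examples.

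\section{Automorphisms of RAAGs and duality groups}\label{basics}

This section fixes notation and records the standard facts we need.

\subsection{Special subgroups and generators}
Let $\Gamma$ be a finite simplicial graph. The group $\AG$ is generated by the vertices, subject to the relations that adjacent vertices commute. We identify a set $\Delta$ of vertices with the subgraph it induces, and write $A_\Delta$ for the subgroup it generates. The set of neighbors of $v$ is $lk(v)$, and $st(v)=lk(v)\cup\{v\}$.

We have $A_\Delta\cap A_{\Delta'}=A_{\Delta\cap\Delta'}$. The center $Z(A_\Delta)$ is generated by the vertices of $\Delta$ adjacent to all the others, so it is a direct factor. The centralizer of $A_\Delta$ is $Z(A_\Delta)\times A_{\Delta^\perp}$ and the normalizer is $A_\Delta\times A_{\Delta^\perp}$ (see \cite{CCV}).

\begin{lem}\label{conj} If $st(v)\subseteq\Delta$, then $A_\Delta$ is the only conjugate of $A_\Delta$ containing $v$.
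\end{lem}
\begin{proof} Suppose $gvg\inv\in A_\Delta$, and let $q\colon\AG\to A_\Delta$ be the retraction that kills the other vertices. Then $q(g)\inv g$ centralizes $v$, so it lies in $A_{st(v)}$. Hence $g\in A_\Delta$.
\end{proof}

By \cite{Lau,Ser}, the following automorphisms generate a subgroup $Out^0(\AG)$ of finite index in $Out(\AG)$. Each fixes the vertices not mentioned.
\begin{itemize}
\item {\em Inversions} $u\mapsto u\inv$.
\item {\em Partial conjugations}, which conjugate one component of $\Gamma-st(x)$ by $x$.
\item {\em Folds} $u\mapsto ux$ and $u\mapsto xu$, where $u\ne x$ and $lk(u)\subseteq lk(x)$.
\item {\em Twists} $u\mapsto ux$, where $u\neq x$ and $st(u)\subseteq st(x)$.
\end{itemize}
The first three types generate a subgroup $U^0(\AG)$, which has finite index in the untwisted subgroup $\UG$. Both $Out(\AG)$ and $\UG$ have type VF, that is, they have subgroups of finite index with finite classifying spaces \cite{DW,CSV}.

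\subsection{Depth, dimension and defect}
Fix a field $\Bbbk$ and write $\cH^j(G)=H^j(G;\Bbbk G)$.

\begin{definition} Suppose $G$ has type $FP_\infty$ and $\{j:\cH^j(G)\neq0\}$ is finite and non-empty. The least element of this set is $\depth G$ and the greatest is $\dim G$. The {\em defect} of $G$ is $\df G=\dim G-\depth G$.
\end{definition}

These numbers are unchanged on passing to a subgroup of finite index. If $G$ has a finite classifying space they are defined, and $\dim G$ is the cohomological dimension of $G$ over $\Bbbk$.

\begin{lem}\label{additive} If depth and dimension are defined for a normal subgroup $N$ of $G$ and for $G/N$, then they are defined for $G$, and each is the sum of its values on $N$ and $G/N$.
\end{lem}
\begin{proof} Type $FP_\infty$ is closed under extensions. Since $N$ has type $FP_\infty$, the $G/N$-module $H^q(N;\Bbbk G)$ is induced from the vector space $\cH^q(N)$. So the Hochschild--Serre spectral sequence has $E_2^{pq}=\cH^p(G/N)\otimes\cH^q(N)$. The non-zero terms of least and greatest total degree are corners, so they survive.
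\end{proof}

\begin{lem}\label{fields} A group $G$ of type VF is a virtual duality group if and only if $\df G=0$ for every field and $\dim G$ is independent of the field.
\end{lem}
\begin{proof} We may assume $G$ has a finite classifying space. One direction is the universal coefficient theorem. Conversely, suppose $\cH^*(G)$ is concentrated in degree $d$ for every field. The same theorem shows that $H^j(G;\Z G)$ is torsion and divisible for $j\neq d$, and torsion-free for $j\ne d+1$. It remains to exclude $H^{d+1}(G;\Z G)\neq0$. This would be the top non-zero group, hence a finitely generated $G$-module. It would then have finite exponent, contradicting divisibility.
\end{proof}

Finitely generated nilpotent groups, $SL(n,\Z)$ and $Out(F_n)$ are virtual duality groups, so they have defect $0$. The dimension of a RAAG $A_\Delta$ is the size of a largest clique in $\Delta$. Its depth is positive if $\Delta\neq\emptyset$, and is $1$ if $\Delta$ is disconnected. In general the depth can be read from the links in the flag complex \cite{JM}.

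A flag complex of dimension $d-1$ is {\em Cohen--Macaulay} if the link of each simplex with $j\geq0$ vertices has reduced integral homology only in degree $d-1-j$. By \cite{BM} and Lemma~\ref{fields}, $\Delta$ is Cohen--Macaulay if and only if $\df A_\Delta=0$ for every field. The empty graph is Cohen--Macaulay, and a disconnected graph is Cohen--Macaulay if and only if it has no edges.

\section{Fouxe-Rabinovitch groups and outer space for a free product}\label{review}

Here we describe the cube complex that will be used in Section~\ref{partitions}. Let
\[G=B_1*\cdots*B_k*F_r,\]
where the $B_i$ are non-trivial RAAGs, possibly cyclic or freely decomposable. Consider the automorphisms of $G$ that restrict to a conjugation on each $B_i$. They are generated by the automorphisms that conjugate one $B_i$ by a generator of $G$, together with inversions and folds of the generators of $F_r$ (see \cite{Gil,DW}). Their image in $Out(G)$ is the {\em Fouxe-Rabinovitch group} $\FR$.

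For the rest of this section and the next we assume $k\geq1$ and $k+r\geq2$.

\begin{notation*}\end{notation*}
We write $a_i=\depth B_i$, $d_i=\dim B_i$ and $z_i=\operatorname{rank}Z(B_i)$, and we set
\[d=\max_i d_i,\qquad m=2r+k-2.\]

\begin{definition} A {\em Grushko tree} is a minimal $G$-tree with trivial edge stabilizers whose non-trivial vertex stabilizers are exactly the conjugates of the $B_i$. Vertices with non-trivial stabilizer are {\em special}, and all other vertices must have valence at least $3$. We write $v_i(T)$ for the valence in $T/G$ of the special vertex with group $B_i$.
\end{definition}

A {\em forest} in $T$ is a set $\Phi$ of edge orbits such that the collapsed tree $T/\Phi$ is again a Grushko tree. The {\em spine} $K$ is the cube complex with a cube $(T,\Phi)$ of dimension $\#\Phi$ for each such pair. Its faces of codimension one are $(T,\Phi-e)$ and $(T/e,\Phi-e)$, for $e\in\Phi$.

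\begin{thm}[\cite{GL,Lev}]\label{spine} The complex $K$ is contractible, and $\FR$ acts with finitely many orbits of cubes. The elements of $\FR$ which fix $T$ and act trivially on $T/G$ form a group
\[\Tw(T)\cong\prod_{i=1}^k B_i^{v_i(T)}/Z(B_i),\]
where each center is embedded diagonally.
\end{thm}

Since $Z(B_i)$ is a direct factor of $B_i$, the group $\Tw(T)$ is a RAAG. By Lemma~\ref{additive},
\begin{equation}\label{twist}
\depth\Tw(T)=\sum_i\big(v_i(T)a_i-z_i\big),\qquad \dim\Tw(T)=\sum_i\big(v_i(T)d_i-z_i\big).
\end{equation}

Let $\FR_3$ be the kernel of the action of $\FR$ on $H_1(G;\Z/3)$. An element of $\FR_3$ that fixes $T$ induces an automorphism of the graph $T/G$. This automorphism fixes the special vertices, which include all leaves, and acts trivially on $H_1(T/G;\Z/3)$. It is therefore the identity. So the stabilizer in $\FR_3$ of a cube $(T,\Phi)$ is $\FR_3\cap\Tw(T)$, and it fixes the cube pointwise. In particular $\FR_3$ has a finite classifying space.

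\begin{lem}[cf.\ \cite{DSW,MV}]\label{abelian} $\FR$ contains a free abelian group of rank $\sum_i(d_i-z_i)+md$.
\end{lem}
\begin{proof} Say $d_1=d$. Let $T/G$ have $r$ loops at the vertex $B_1$ and one edge from $B_1$ to each other $B_i$. Then $v_1=m+1$ and $v_i=1$ for $i>1$. By (\ref{twist}), the RAAG $\Tw(T)$ has a clique of the required size.
\end{proof}

\section{Compatible partitions and cohomology with compact supports}\label{partitions}

In this section we compute the depth of $\FR$. We begin with two results on partitions of a finite set, then apply them to trees.

For a simplicial complex $X$, let $\bar C(X)$ be its augmented cochain complex over $\Bbbk$, graded by the {\em number of vertices} of a simplex. Thus the empty simplex has degree $0$, and joins correspond to tensor products. A partition of a set into two sides is {\em thick} if neither side has fewer than two elements. Two partitions are {\em compatible} if some side of one is disjoint from some side of the other. A real function $f$ on subsets is {\em submodular} if $f(X\cap Y)+f(X\cup Y)\le f(X)+f(Y)$.

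\subsection{Nested partitions}

\begin{lem}\label{nest} Let $W$ be a set with $b\geq1$ elements, let $f$ be a submodular function on its subsets, and suppose $f(\emptyset),f(W)\geq\lambda$. Let $\Sigma^+$ be the complex of chains of non-empty proper subsets $Y$ with $f(Y)\geq\lambda$. Then $\bar C(\Sigma^+)$ has no cohomology outside degree $b-1$.
\end{lem}
\begin{proof} The chains of all non-empty proper subsets form a sphere $\Sigma$ of dimension $b-2$. Let $\Sigma^-$ be the full subcomplex spanned by the sets with $f<\lambda$. If $\Sigma^-$ is empty then $\Sigma^+=\Sigma$ and we are done. Otherwise we show that $\Sigma^-$ is contractible, so that $\Sigma^+$ is acyclic by Alexander duality.

Identify subsets with vertices of the cube $[0,1]^W$. Chains of subsets triangulate this cube as the join of $\Sigma$ with the diagonal from $\emptyset$ to $W$. Extend $f$ affinely over each simplex. By a theorem of Lov\'asz \cite{Lov}, submodularity makes the extension convex. So $\Omega=\{f<\lambda\}$ is convex, and it misses the diagonal.

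Projection to $\R^W/\R(1,\dots,1)$ identifies $\Sigma$ with the sphere of rays from the origin. A point on a join segment from the diagonal to $p\in\Sigma$, other than its initial point, goes to the ray of $p$. If such a point lies in $\Omega$ then so does $p$, because $f$ is affine on the segment and at least $\lambda$ on the diagonal. Hence $\Omega\cap\Sigma$ is the set of rays through a non-empty convex set that misses the origin, and so it is contractible. Finally, $\Omega\cap\Sigma$ deformation retracts to $\Sigma^-$, linearly in each simplex.
\end{proof}

\subsection{Ascending partitions}

\begin{definition} A {\em weighted set} is a finite set $P$ with at least three elements, equipped with
\begin{itemize}
\item a submodular function $X\mapsto|X|$ satisfying $|X|=|P-X|$, and
\item a finite list of {\em demands} $(x,y,\lambda)$, where $x\neq y$ lie in $P$ and $\lambda\in\R$.
\end{itemize}
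A subset $X$, or the partition it determines, is {\em ascending} if there is a demand $(x,y,\lambda)$ such that $X$ separates $x$ from $y$ and $|X|\geq\lambda$. The simplices of the complex $\Asc(P)$ are the pairwise compatible collections of thick ascending partitions.
\end{definition}

\begin{prop}\label{ascending} If every one-element subset of $P$ is ascending, then $\bar C(\Asc(P))$ has no cohomology outside degree $\#P-3$.
\end{prop}
\begin{proof} We induct on $\#P$. Choose a demand $(x,y,\lambda)$ with $\lambda$ least. A set separating $x$ from $y$ is then ascending if and only if $|X|\geq\lambda$. In particular $|\{x\}|,|\{y\}|\geq\lambda$.

Put $W=P-\{x,y\}$. A thick partition has either a side $X\subseteq W$ with $\#X\geq2$, or a side $\{x\}\cup Y$ with $\emptyset\ne Y\subsetneq W$. Compatibility means that any two of the sets $X$ are nested or disjoint, any two of the sets $Y$ are nested, and each $X$ is contained in or disjoint from each $Y$.

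Given a simplex of $\Asc(P)$, its maximal sets $X$ and the points of $W$ outside them form a decomposition $\pi$ of $W$ into blocks. Every block is ascending. For a block $B$ with $\#B\geq2$, let $P_B$ be the weighted set obtained by shrinking $P-B$ to a point and discarding the demands with both points in $P-B$. It is smaller than $P$, and its one-element subsets are ascending. A simplex with decomposition $\pi$ consists of
\begin{itemize}
\item the blocks $B$ with $\#B\geq2$,
\item an arbitrary simplex of $\Asc(P_B)$ for each of these blocks, and
\item an arbitrary chain of non-empty proper unions of blocks $Y$ with $|\{x\}\cup Y|\geq\lambda$.
\end{itemize}
Adding a vertex to a simplex either preserves $\pi$ or lowers the number $b$ of blocks. So if we filter by $b$, the associated graded complex is a direct sum over $\pi$ of tensor products. By induction, a block with $\#B\geq2$ contributes only in degree $1+(\#P_B-3)=\#B-1$. By Lemma~\ref{nest}, applied to the set of blocks with $f(Y)=|\{x\}\cup Y|$, the chains contribute only in degree $b-1$. The total is $(\#W-b)+(b-1)=\#P-3$. This argument also covers the case $\#P=3$, where there are no blocks with $\#B\geq2$.
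\end{proof}

When $P$ consists of the generators of a free group and their inverses, and $y=x\inv$, the chains in this proof are the nests that give commuting Whitehead automorphisms in \cite{MV}.

\subsection{Trees with prescribed leaves}
Let $F$ be a free group of rank $g\geq0$ acting freely on a set $H$ with $s\geq1$ orbits, where $2g+s\geq2$.

\begin{definition} An {\em $H$-tree} is a tree with a free cocompact action of $F$, whose vertex set contains $H$ equivariantly, and whose other vertices have valence at least $3$. It is {\em nuclear} if every vertex lies in $H$, and {\em leafy} if every vertex of $H$ has valence $1$.
\end{definition}

Forests and cubes $(T,\Phi)$ for $H$-trees are defined as in Section~\ref{review}. If $T$ is leafy then $(T,\Phi)$ is a face of only finitely many cubes, and their trees are leafy too. So the finitely supported cubical cochains on the cubes with $T$ leafy form a complex, which we call $C(F,H)$.

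\begin{prop}\label{leafy} The complex $C(F,H)$ has no cohomology outside degree $2g+s-2$. It has non-zero cohomology if and only if $s\geq2$.
\end{prop}
\begin{proof} We first order the nuclear trees. Fix one of them, $\rho_0$. Choose positive $F$-invariant weights $\epsilon(p)$ on the unordered pairs $p$ in $H$, small enough that
\[\|\rho\|=\sum_{p\bmod F}\epsilon(p)\,d_\rho(p)\]
converges for $\rho=\rho_0$. Here $d_\rho(p)$ is the distance in $\rho$ between the two points. Any two $H$-trees give bi-Lipschitz metrics on $H$, so the sum converges for all of them. There are countably many nuclear trees, and each is determined by its metric. A generic choice of weights therefore gives them distinct norms.

Only finitely many nuclear trees have norm below a given bound. Indeed, $\rho$ is determined by the graph $\rho/F$ and the paths in it that represent the edges of $\rho_0$, and the norm bounds the lengths of these paths.

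For $X\subseteq H$, let $|X|$ be the total weight of the pairs separated by $X$. This function is submodular. For an edge $e$ of an $H$-tree let $|e|=|X|$, where $X$ is the part of $H$ on one side of $e$. Then $\|\rho\|$ is the sum of $|e|$ over the edge orbits of $\rho$.

Define the {\em height} of $(T,\Phi)$ to be the nuclear collapse of $T/\Phi$ with the largest norm. The height of a cube is at most the height of each of its faces. So height gives an increasing filtration of $C(F,H)$ by subcomplexes, with one quotient $C_\rho$ for each nuclear tree $\rho$.

To describe $C_\rho$, choose one vertex $x$ of $\rho$ in each orbit. Let $P_x$ consist of $x$ and the half-edges at $x$. Each half-edge stands for the part of $H$ beyond it, so $|\cdot|$ is defined on subsets of $P_x$. An $H$-tree that collapses to $\rho$ is given by a compatible collection of partitions of each $P_x$, with one partition for each new edge orbit. The partitions allowed are the thick ones and, if $\#P_x\geq3$, the {\em root} $\{x\,|\,P_x-x\}$. The tree is leafy exactly when all roots are used.

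We make $P_x$ a weighted set when $\#P_x\geq3$. An edge $e$ of $\rho/F$ which is a loop at $x$, with half-edges $e^+$ and $e^-$, gives the demand $(e^+,e^-,|e|)$. An edge $e$ with just one half-edge $e^+$ at $x$ gives the demand $(e^+,x,|e|)$. A partition $\alpha$ separates the two points of the demand for $e$ exactly when inserting $\alpha$ and then collapsing $e$ produces a nuclear tree. This tree differs from $\rho$ and has norm $\|\rho\|+|\alpha|-|e|$. Thus $\alpha$ is ascending if and only if some such exchange increases the norm.

The maximal forests of an $H$-tree $T$ are the spanning trees of the graph obtained from $T/F$ by identifying all points of $H/F$. A spanning tree has least weight if and only if no single exchange lowers its weight. It follows that $C_\rho$ has a basis of pairs $(\Psi,\Phi)$, where $\Psi$ is a collection of partitions as above containing all roots, and $\Phi\subseteq\Psi$ contains every ascending member of $\Psi$. The coboundary either adds a member of $\Psi$ to $\Phi$, or adds a new partition to both.

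The pairs for which $\Psi$ has a non-ascending member span a subcomplex. If we filter it by $\#\Psi$, then each $\Psi$ contributes a copy of $\bar C$ of the simplex on its non-ascending members. So this subcomplex is acyclic. If some root is not ascending, it is all of $C_\rho$. Otherwise the quotient is
\[\bigotimes_{\#P_x\geq3}\bar C(\Asc(P_x)),\]
with each factor shifted up by one degree for its root. In this case every one-element subset of $P_x$ is ascending: a half-edge satisfies its own demand, and $\{x\}$ is a side of the root. The graph $\rho/F$ has $s$ vertices and $g+s-1$ edges. By Proposition~\ref{ascending}, $C_\rho$ has cohomology only in degree
\[\sum_x(\#P_x-2)=2(g+s-1)-s=2g+s-2.\]
This proves the first statement, and shows that the cohomology of $C(F,H)$ is the direct sum of the cohomologies of the $C_\rho$.

If $s=1$ there is one root. It separates no demand, so every $C_\rho$ is acyclic. If $s\geq2$, let $\rho$ have least norm. Then every partition that separates a demand is ascending. Each vertex of $\rho/F$ meets an edge that is not a loop, so every root is ascending. Moreover $\Asc(P_x)$ contains the sphere formed by all thick partitions separating one given demand. This sphere has the same dimension as $\Asc(P_x)$, namely $\#P_x-4$. Hence $C_\rho$ has non-zero cohomology.
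\end{proof}

\subsection{The depth of a Fouxe-Rabinovitch group}
We return to the spine $K$. Let $K_\nu$ consist of the cubes $(T,\Phi)$ with $\sum_i v_i(T)\geq\nu$. Collapsing an edge with a special endpoint raises this sum, and collapsing any other edge preserves it. So the $K_\nu$ are invariant subcomplexes, and $K=K_k$. Write $\bH^*$ for $\FR_3$-equivariant cohomology with coefficients in $\Bbbk\FR_3$. Since $K$ is contractible, $\bH^*(K)=\cH^*(\FR_3)$.

A {\em region} of a Grushko tree $T$ is the closure $R$ of a component of the complement of the special vertices. Its stabilizer $F_R$ acts freely on it, and $R$ is a leafy $H_R$-tree, where $H_R$ is its set of special vertices. Write $g_R$ for the rank of $F_R$ and $s_R$ for the number of orbits in $H_R$. The {\em chamber} $c$ of $T$ is the set of Grushko trees obtained by equivariantly replacing each region $R$ by a leafy $H_R$-tree. Put
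\[C(c)=\bigotimes_{R\bmod G}C(F_R,H_R).\]
The valences $v_i$ are constant on a chamber. So is the stabilizer in $\FR_3$, which we denote $\Tw_c$. This is because an element of the stabilizer covers the identity of $T/G$, and so agrees on each region with an element of $G$.

\begin{lem}\label{strata} With $p=m+k-\nu$, we have
\[\bH^j(K_\nu,K_{\nu+1})\cong\bigoplus_c H^p(C(c))\otimes\cH^{j-p}(\Tw_c),\]
where the sum is over all chambers with $\sum_iv_i=\nu$. Moreover $H^p(C(c))\neq0$ if and only if $s_R\geq2$ for every region.
\end{lem}
\begin{proof} We use the equivariant spectral sequence of the pair \cite[VII.7]{Bro}. There are finitely many orbits of cubes, and each stabilizer $\Tw_c$ has type $FP_\infty$. So $H^q(\Tw_c;\Bbbk\FR_3)$ is induced from $\cH^q(\Tw_c)$, and the $E_1$ page is a direct sum with one copy of $\cH^*(\Tw_c)$ for every cube of $K_\nu$ outside $K_{\nu+1}$.

If one such cube is a face of another, their trees lie in the same chamber. A forest in $T$ is the same thing as a forest in each orbit of regions. Hence $E_1^{*,q}=\bigoplus_cC(c)\otimes\cH^q(\Tw_c)$ as a complex.

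We have $\sum_Rs_R=\nu$, and the Euler characteristic of $T/G$ is $1-r=\sum_R(1-g_R)-(\nu-k)$. So $\sum_R(2g_R+s_R-2)=p$. By Proposition~\ref{leafy} the $E_2$ page lies in column $p$, and both statements follow.
\end{proof}

\begin{thm}\label{FR} For every field, $\dim\FR=\sum_i(d_i-z_i)+md$ and
\[\depth\FR=\begin{cases}\sum_i(a_i-z_i)+m&\text{if }k\geq2,\\ 2a_1-z_1+m-1&\text{if }k=1.\end{cases}\]
\end{thm}
\begin{proof} By Lemma~\ref{strata} and (\ref{twist}), a chamber with non-zero contribution has lowest and highest degrees
\begin{equation}\label{range}
\sum_i(a_i-z_i)+m+\sum_i(v_i-1)(a_i-1)\quad\text{and}\quad\sum_i(d_i-z_i)+m+\sum_i(v_i-1)(d_i-1).
\end{equation}
Since $\sum_i(v_i-1)=m-p\le m$, this gives the upper bound on the dimension. Lemma~\ref{abelian} gives the lower bound.

Let $j$ be the asserted depth, and suppose first that $k\geq2$. Every $a_i\geq1$, so (\ref{range}) shows that $\bH^*(K_\nu)$ vanishes below degree $j$ for all $\nu$. In particular $\bH^j(K_k,K_{k+1})$ injects into $\bH^j(K)$. A chamber with all $v_i=1$ has a single orbit of regions, with $s_R=k\geq2$. It makes a non-zero contribution in degree $j$, as required.

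Now suppose $k=1$. Chambers with $v_1=1$ contribute nothing, so $\bH^*(K)=\bH^*(K_2)$. By (\ref{range}), $\bH^*(K_\nu)$ vanishes below degree $j$ for $\nu\geq2$. So $\bH^j(K_2,K_3)$ injects into $\bH^j(K_2)$. Take a tree whose special vertex has valence $2$ in $T/G$ and lies on an embedded circle. It has a single orbit of regions, with $s_R=2$, and its chamber contributes in degree $j$.
\end{proof}

Taking every $B_i$ to be free, so that $a_i=d_i=1$, gives a relative form of the Bestvina--Feighn theorem.

\begin{cor} Let $F_n=B_1*\cdots*B_k*F_r$ be any free decomposition. The subgroup of $Out(F_n)$ acting by conjugation on each $B_i$ is a virtual duality group.
\end{cor}

\section{Separators and normal subgroups of $Out(\AG)$}\label{separators}

In this section we locate the Fouxe-Rabinovitch groups inside $Out(\AG)$. If $C$ is a set of vertices, $\partial C$ denotes the set of vertices outside $C$ with a neighbor in $C$. The empty set is a minimal separator when $\Gamma$ is disconnected, and $\emptyset^\perp=\Gamma$. If $C$ is a component of $\Gamma-st(x)$, or of $\Gamma-S$ for a minimal separator $S$, then $\partial C$ is a minimal separator with $C$ as a full component.

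\subsection{The group of a separator}
Fix a minimal separator $S$. Each vertex of $S^\perp$ lies in a full component. We sort the full components into three types:
\begin{itemize}
\item $r$ {\em free vertices}, which are the full components with a single vertex;
\item $h$ {\em hairs}, which are the full components disjoint from $S^\perp$;
\item the remaining full components $C_1,\dots,C_k$.
\end{itemize}
Put $B_i=A_{C_i\cap S^\perp}$ and $Z_S=Z(A_S)$. The centralizer of $A_S$ is $Z_S\times G_S$, where
\[G_S=A_{S^\perp}=B_1*\cdots*B_k*F_r.\]
If $C$ is a hair then $A_{C\cup S}$ is its own normalizer, so
\begin{equation}\label{hair}
\text{an element of $Z_S\times G_S$ that normalizes $A_{C\cup S}$ lies in $Z_S$.}
\end{equation}

\begin{definition} Consider pairs $(\psi,(g_C))$, where $\psi\in Aut(G_S)$ is a conjugation on each $B_i$, and $g_C\in G_S$ for each hair $C$. They form a group with product
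\[(\psi,(g_C))(\psi',(g'_C))=(\psi\psi',(\psi(g'_C)g_C)).\]
Let $\cF_S$ be its quotient by the pairs $(x\mapsto gxg\inv,(g,\dots,g))$, for $g\in G_S$.
\end{definition}

Writing $\FR_S$ for the Fouxe-Rabinovitch group of $G_S$, we have an exact sequence
\begin{equation}\label{hairs}
1\to G_S^h/Z(G_S)\to\cF_S\to\FR_S\to1,
\end{equation}
in which the kernel is read as trivial if $h=0$.

\begin{definition} Let $\widetilde W_S$ be the group of automorphisms of $\AG$ that fix $A_S$ pointwise and restrict to a conjugation $x\mapsto g_Cxg_C\inv$ on $A_{C\cup S}$, for every component $C$ of $\Gamma-S$ other than the free vertices. Let $W_S$ be its image in $Out(\AG)$.
\end{definition}

Each $g_C$ necessarily lies in $Z_S\times G_S$. A partial conjugation of a component $C$ lies in $W_{\partial C}$, and a fold of $u$ lies in $W_{lk(u)}$.

\begin{lem}\label{theta} The group $W_S$ is contained in $Out^0(\AG)$, and there is a homomorphism $\Theta_S\colon W_S\to\cF_S$ which maps $W_S\cap U^0(\AG)$ onto $\cF_S$. Its kernel is generated by a finitely generated abelian group $E_S$ together with elements of the groups $W_{S'}$ for $S'\subsetneq S$.
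\end{lem}
\begin{proof} An element $\tau\in\widetilde W_S$ preserves $Z_S\times G_S$ and fixes $Z_S$, so it induces an automorphism $\psi$ of $G_S$. For a hair $C$, the image of $g_C$ in $G_S$ is well defined by (\ref{hair}). These data are multiplicative in $\tau$. The inner automorphisms in $\widetilde W_S$ are the conjugations by $Z_S\times G_S$, so we obtain $\Theta_S$.

If $x$ is a vertex in $Z_S\times G_S$ and $C$ is a component of $\Gamma-S$, then $\partial C\subseteq st(x)$. So conjugating $C$ by $x$ is a product of partial conjugations. Such automorphisms, together with inversions and folds of free vertices, map onto a generating set of $\cF_S$. This proves surjectivity.

Let $E_S$ be generated by the following automorphisms, where $z$ runs over the vertices in $Z_S$:
\begin{itemize}
\item conjugation of a hair by $z$;
\item conjugation of $C_i$ by $z$ or by a vertex in $Z(B_i)$;
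\item the twists $u\mapsto uz$ of the free vertices $u$.
\end{itemize}
They all fix $Z_S$ and each $B_i$, so they commute. They lie in $\ker\Theta_S$ and in $Out^0(\AG)$.

An element of $\ker\Theta_S$ has a representative with $\psi=1$ and with $g_C\in Z_S$ for every hair. The centralizer of $B_i$ in $G_S$ is $Z(B_i)$, so $g_{C_i}\in Z_S\times Z(B_i)$. After multiplying by an element of $E_S$, this representative fixes all full components. It is then a product of automorphisms, each conjugating one non-full component $C$ by an element of $Z_S\times G_S$. Such an automorphism lies in $\ker\Theta_S$, in $Out^0(\AG)$ and in $W_{\partial C}$, and $\partial C\subsetneq S$. This describes the kernel and shows that $W_S\le Out^0(\AG)$.
\end{proof}

\begin{lem}\label{generators} The group $Out^0(\AG)$ is generated by automorphisms of two kinds:
\begin{enumerate}
\item automorphisms preserving $A_S$ and every $A_{C\cup S}$, where $C$ is a component of $\Gamma-S$;
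\item partial conjugations of a whole component $C$ of $\Gamma-S$, and folds of a vertex that forms such a component.
\end{enumerate}
Those of the first kind normalize $W_S$, and those of the second kind lie in $W_{\partial C}$. If $C$ is full and is not a free vertex, then $Out^0(\AG)$ preserves the conjugacy class of $A_{C\cup S}$.
\end{lem}
\begin{proof} Inversions, and partial conjugations by vertices of $S$, are of the first kind.

Let $x$ lie in a component $C_0$ of $\Gamma-S$. Some full component $C'$ differs from $C_0$, and $C'\cup(S-lk(x))$ is connected and disjoint from $st(x)$. So at most one component of $\Gamma-st(x)$ meets $S$. The product of all partial conjugations by $x$ is inner, so we may omit that component. Any other component of $\Gamma-st(x)$ either lies in $C_0$, giving the first kind, or is a component of $\Gamma-S$, giving the second.

Now consider a fold or twist that multiplies $u$ by $x$, so $lk(u)\subseteq st(x)$. If $u\in S$ then $u$ has neighbors in two different components, which forces $x\in S$. If $u\in C$ and $x\notin C\cup S$, then $lk(u)\subseteq S$, so $C=\{u\}$ and we have a fold of the second kind. All other cases are of the first kind.

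The first kind normalizes $\widetilde W_S$ by the definition of that group. For the last statement, note that each generator of the second kind restricts to a conjugation on $A_{C\cup S}$.
\end{proof}

\begin{lem}\label{independent} Let $N$ be generated by groups $W_{S'}$ with $S\not\subseteq S'$. Then $N\cap W_S\subseteq\ker\Theta_S$.
\end{lem}
\begin{proof} Let $Q$ be the group of outer automorphisms having a representative that fixes $G_S$ pointwise and preserves $A_{C\cup S}$ for every full component $C$.

We first show that $W_{S'}\le Q$. Choose $s\in S-S'$, and let $C'$ be its component in $\Gamma-S'$. Then $lk(s)\subseteq C'\cup S'$, and $lk(s)=S'$ if $s$ is a free vertex for $S'$. In either case each element of $W_{S'}$ has a representative $\tau$ fixing $lk(s)$ pointwise. Now $lk(s)$ contains $S^\perp$ and meets every full component $C$ of $\Gamma-S$. If $C$ is a free vertex, $\tau$ fixes it and so preserves its centralizer $A_{C\cup S}$. Otherwise $\tau(A_{C\cup S})$ is conjugate to $A_{C\cup S}$ by Lemma~\ref{generators}, and it contains a vertex of $C$. By Lemma~\ref{conj} the two groups are equal.

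Next suppose that $\tau\in\widetilde W_S$ represents an element of $Q$. Let $\tau'$ be a representative as in the definition of $Q$. There are at least two full components, so $\tau'$ preserves $A_S$. Hence $\tau'$ differs from $\tau$ by conjugation by an element of $A_S\times G_S$. Conjugation by $A_S$ does not affect the defining properties of $\tau'$, so we may assume this element lies in $G_S$. Then $\tau'\in\widetilde W_S$. It fixes $G_S$, and $g_C\in Z_S$ for each hair by (\ref{hair}). So it lies in $\ker\Theta_S$.
\end{proof}

\subsection{A normal series}
List the minimal separators as $S_1,\dots,S_\ell$ in order of non-decreasing size. Let $N_j$ be generated by $W_{S_1},\dots,W_{S_j}$, and let $N_0=1$.

\begin{prop}\label{series} Each $N_j$ is normal in $Out^0(\AG)$, and:
\begin{enumerate}
\item $N_j/N_{j-1}$ maps onto $\cF_{S_j}$ with finitely generated abelian kernel.
\item A subgroup of finite index in $Out^0(\AG)/N_\ell$ maps onto a product of groups $SL(n_i,\Z)$ with finitely generated nilpotent kernel.
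\item Statement $(1)$ also holds for the groups $N_j\cap U^0(\AG)$, and $N_\ell\cap U^0(\AG)$ has finite index in $U^0(\AG)$.
\end{enumerate}
\end{prop}
\begin{proof} Suppose $N_{j-1}$ is normal, and put $S=S_j$. Each generator in Lemma~\ref{generators} either lies in $N_j$ or normalizes $W_S$. So $N_j=N_{j-1}W_S$ is normal.

We have $N_j/N_{j-1}\cong W_S/(N_{j-1}\cap W_S)$. No earlier separator contains $S$, so by Lemma~\ref{independent} the map $\Theta_S$ is defined on this quotient. By Lemma~\ref{theta} its kernel is the image of $E_S$. This proves (1).

The group $N_\ell$ contains all folds and partial conjugations. The inversions generate a finite group, which normalizes the group $T(\AG)$ generated by the twists. So $N_\ell T(\AG)$ has finite index in $Out^0(\AG)$. A product of twists sends each vertex $u$ into the abelian group generated by $\{x:st(u)\subseteq st(x)\}$. Hence $T(\AG)$ acts faithfully on $H_1(\AG)$.

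The action of $Out^0(\AG)$ on $H_1(\AG)$ is block triangular with respect to the preorder $lk(u)\subseteq st(x)$. Each maximal set of $n_i\geq2$ vertices with a common star gives a diagonal block. Let $\beta$ be the projection to these blocks. It maps $T(\AG)$ onto $\prod SL(n_i,\Z)$. The kernel of this map is a group of unitriangular integer matrices, so it is finitely generated and nilpotent.

To prove (2) it remains to check that $\beta(W_S)=1$ for all $S$. The group $W_S$ fixes the homology class of every vertex except the free vertices. A free vertex $u$ shares its star with no other vertex, because every neighbor of $u$ lies in $S$ and so has a neighbor in another full component. Thus $\beta(W_S)=1$.

For (3), the successive quotients of the groups $N_j\cap U^0(\AG)$ embed in those of the $N_j$, and they still map onto $\cF_{S_j}$ by Lemma~\ref{theta}. Finally, $U^0(\AG)$ is generated modulo $N_\ell$ by inversions.
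\end{proof}

\section{Virtual duality}\label{duality}

We can now add up the contributions of the separators.

\begin{definition} Let $S$ be a minimal separator, with $k$, $r$, $h$ and $B_i$ as in Section~\ref{separators}. Let $d$ be the size of a largest clique in $S^\perp$, and put $\delta=\sum_i\df B_i$. Set
\[
\df(S)=\begin{cases}
0&\text{if }k=0,\\
h\delta&\text{if }k=1\text{ and }r=0,\\
2\delta+(2r+h-2)(d-1)&\text{if }k=1\text{ and }r\geq1,\\
\delta+(2r+k+h-2)(d-1)&\text{if }k\geq2.
\end{cases}
\]
\end{definition}

\begin{thm}\label{formula} For every graph $\Gamma$ and every field,
\[\df Out(\AG)=\df\UG=\sum_S\df(S),\]
where $S$ runs over the minimal separators of $\Gamma$. The dimensions of both groups are independent of the field.
\end{thm}
\begin{proof} By Proposition~\ref{series} and Lemma~\ref{additive}, it is enough to show that $\df\cF_S=\df(S)$ and that $\dim\cF_S$ is independent of the field. We use the sequence (\ref{hairs}).

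If $k=0$ then $G_S$ is free, and both ends of (\ref{hairs}) are virtual duality groups. If $k=1$ and $r=0$ then $\cF_S=B_1^h/Z(B_1)$, which has defect $h\delta$.

In the other cases $G_S$ is a non-trivial free product, with trivial center, depth $1$ and dimension $d$. So the kernel in (\ref{hairs}) has defect $h(d-1)$. By Theorem~\ref{FR}, the quotient has defect $2\delta+(2r-2)(d-1)$ if $k=1$, and $\delta+(2r+k-2)(d-1)$ if $k\geq2$. In every case the dimensions involved are independent of the field.
\end{proof}

\begin{thm}\label{main} The group $Out(\AG)$ is a virtual duality group if and only if every minimal separator $S$ satisfies the following conditions.
\begin{enumerate}
\item For each full component $C$, the graph $C\cap S^\perp$ is Cohen--Macaulay.
\item If $S$ has at least three full components, then $S^\perp$ is Cohen--Macaulay.
\end{enumerate}
The same statement holds for $\UG$.
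\end{thm}
\begin{proof} The terms $\df(S)$ are non-negative. By Lemma~\ref{fields} and Theorem~\ref{formula}, we must show that $\df(S)=0$ for every field if and only if (1) and (2) hold. Condition (1) says exactly that $\delta=0$ for every field.

If $k=0$ then $S^\perp$ has no edges, so both conditions hold, and $\df(S)=0$. If $k=1$ and $r=0$ then $h\geq1$, and (2) follows from (1) because $S^\perp\subseteq C_1$. In the remaining cases $S^\perp$ is disconnected, so it is Cohen--Macaulay if and only if $d=1$. The coefficient of $d-1$ in $\df(S)$ vanishes precisely when there are just two full components.
\end{proof}

Only separators with $S^\perp\neq\emptyset$ need to be checked. These are the sets $\partial C$, where $C$ is a component of some $\Gamma-st(x)$.

\begin{cor}\label{CM} If $\AG$ is a duality group, then $Out(\AG)$ and $\UG$ are virtual duality groups.
\end{cor}
\begin{proof} We show that $S^\perp$ has no edges for any minimal separator $S$. Let $n$ be the size of a largest clique in $\Gamma$. The case $n=1$ is clear. Otherwise, since the flag complex is Cohen--Macaulay, every vertex lies in an $n$-clique, and any two $n$-cliques are joined by a sequence in which consecutive terms share $n-1$ vertices.

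Choose such a sequence from a clique meeting one component $C$ of $\Gamma-S$ to a clique meeting another. The last term that meets $C$ lies in $C\cup S$, so its intersection with the next term lies in $S$. Thus $S$ contains an $(n-1)$-clique. An edge in $S^\perp$ would extend it to an $(n+1)$-clique.
\end{proof}

\begin{cor} The group $Aut(\AG)$ is a virtual duality group if and only if $\AG$ is a duality group.
\end{cor}
\begin{proof} The group $Aut(\AG)$ is an extension of $Out(\AG)$ by the RAAG $\AG/Z(\AG)$, so it has type VF. By Lemma~\ref{additive} its dimension is independent of the field, and
\[\df Aut(\AG)=\df\AG+\df Out(\AG).\]
Now apply Lemma~\ref{fields} and Corollary~\ref{CM}.
\end{proof}

\section{Examples}\label{examples}

The following examples show how the two conditions of Theorem~\ref{main} can hold or fail.

\begin{example} A connected graph with no triangles is Cohen--Macaulay. For all such graphs, including the trees and the strings of diamonds studied in \cite{MV}, the groups $Aut(\AG)$, $Out(\AG)$ and $\UG$ are virtual duality groups.
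\end{example}

\begin{example} Let $\AG=\Z^2*\Z$. The only minimal separator is $\emptyset$, and it has two full components, each a clique. So $Out(\AG)$ is a virtual duality group, although $\AG$ is not a duality group. The converse of Corollary~\ref{CM} is therefore false.
\end{example}

\begin{example} Let $\AG=\Z^2*F_2$. The separator $\emptyset$ now has three full components, and condition (2) fails. Here $k=1$, $r=2$ and $a_1=d_1=z_1=2$, so the Fouxe-Rabinovitch group has depth $4$ and dimension $6$. The quotient of $Out(\AG)$ by this group is $GL(2,\Z)$. Hence $Out(\AG)$ has depth $5$ and dimension $7$.

This is the smallest graph for which duality fails. A failure of (1) needs at least four vertices in $C$, since connected graphs on at most three vertices are Cohen--Macaulay, and a disconnected $C\cap S^\perp$ with an edge needs a fourth vertex to connect it. It also needs a second component. A failure of (2), when (1) holds, needs an edge and two further components.
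\end{example}

\begin{example} Let $\Delta$ be the $1$-skeleton of a flag triangulation of the real projective plane, and let $\AG=A_\Delta*\Z$. The argument for Corollary~\ref{CM} shows that $S^\perp$ has no edges when $S\neq\emptyset$. So $\df Out(\AG)=\df(\emptyset)=2\df A_\Delta$. By \cite{JM}, $\df A_\Delta$ is $1$ in characteristic $2$ and $0$ otherwise. Thus $Out(\AG)$ satisfies virtual duality over every field of characteristic different from $2$, but not over $\Z$.
\end{example}

\end{document}
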